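\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\diamond$}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\title{The optimal linearization condition for commuting pairs of holomorphic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $N\ge2$ commuting germs $f_j(z)=e^{2\pi i\alpha_j}z+O(z^2)$ with $1,\alpha_1,\dots,\alpha_N$ rationally independent, and let $q_n$ be the denominators of the best simultaneous approximations of $(\alpha_1,\dots,\alpha_N)$. Linearizability is known under the Brjuno condition $\sum q_n^{-1}\log q_{n+1}<\infty$. We prove that $\sum q_n^{-1}\log\log q_{n+1}<\infty$ suffices, with no hypothesis on periodic orbits. For $N=2$ this condition is optimal. For $N\ge3$ we show that it is not optimal, but that nonlinearizable examples exist whenever the terms of the series do not tend to zero.

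\smallskip
\begin{center}{\em AMS Subject Classification: 37F50}\end{center}
\end{abstract}

\tableofcontents

\section{Introduction}

A holomorphic germ $f(z)=e^{2\pi i\alpha}z+O(z^2)$ with irrational rotation number $\alpha$ is linearizable if a holomorphic change of coordinate turns it into a rotation. Let $q_n$ be the denominators of the convergents of $\alpha$. Extending the work of Siegel \cite{Si}, Brjuno \cite{Br} proved that $f$ is linearizable when
\begin{equation}\label{B}
\sum_{n\ge1}\frac{\log q_{n+1}}{q_n}<\infty,
\end{equation}
and Yoccoz \cite{Y} constructed a nonlinearizable germ for every other $\alpha$. P\'erez-Marco \cite{PM1} found that, among germs with no periodic orbits accumulating at the origin, the optimal condition is
\begin{equation}\label{P}
\PP(\alpha):=\sum_{n\ge1}\frac{\log\log q_{n+1}}{q_n}<\infty .
\end{equation}

Now let $f_1,\dots,f_N$ be commuting germs with rotation vector $\alpha=(\alpha_1,\dots,\alpha_N)\in(0,1)^N$. Throughout, $N\ge2$ and $1,\alpha_1,\dots,\alpha_N$ are linearly independent over $\Q$. Conditions \eqref{B} and \eqref{P} still make sense, with $q_n$ the denominators of the best simultaneous approximations (Section 2). Moser \cite{Mo} obtained simultaneous linearization under a Diophantine condition, and P\'erez-Marco \cite{PM2} showed that some arithmetic condition is needed. Biswas \cite{Bi} renormalized along a multidimensional continued fraction. He proved linearizability when a Brjuno-type function $\mathcal B(\alpha)$ is finite, and also when a smaller function $\mathcal B'(\alpha)$ is finite and there are no periodic orbits. The best unconditional result we know of is that of Raissy \cite{Ra}, valid in any dimension, whose hypothesis in dimension one is \eqref{B}. Related optimality questions are raised in \cite{FK} for analytic circle maps and in \cite{ACE} for centralizers.

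We show that, in contrast with the case of one germ, the Brjuno condition is not the right one.

\begin{theorem}\label{T1}
If $N\ge2$ and $\PP(\alpha)<\infty$, then any commuting germs $f_1,\dots,f_N$ with rotation vector $\alpha$ are simultaneously linearizable.
\end{theorem}

\begin{theorem}\label{T2}
If $N=2$ and $\PP(\alpha)=\infty$, there is a nonlinearizable commuting pair with rotation vector $\alpha$.
\end{theorem}

The problem is thus settled for pairs. One might expect the same answer for every $N$, but this is false.

\begin{theorem}\label{T3}
For every $N\ge3$ there is an $\alpha$ with $\PP(\alpha)=\infty$ such that any commuting germs with rotation vector $\alpha$ are simultaneously linearizable.
\end{theorem}

The double logarithm is nevertheless the correct scale for all $N$.

\begin{theorem}\label{T4}
If $N\ge2$ and $\limsup q_n^{-1}\log\log q_{n+1}>0$, there are nonlinearizable commuting germs $f_1,\dots,f_N$ with rotation vector $\alpha$.
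\end{theorem}

We do not determine the exact condition for $N\ge3$. In the appendix we check that $\mathcal B'(\alpha)<\infty$ implies $\PP(\alpha)<\infty$, so Theorem \ref{T1} contains both linearizability statements of \cite{Bi}. We also show that the lower bounds for the Siegel disk given in \cite{Bi} have no analogue under \eqref{P}. Since \eqref{P} holds for $\alpha$ as soon as it holds for $\alpha_1$, Theorem \ref{T1} has a consequence for centralizers: a nonlinearizable germ whose rotation number $\alpha_1$ satisfies \eqref{P} commutes only with germs whose rotation numbers lie in $\Q+\Q\alpha_1$.

The second logarithm comes from a dichotomy. Near a very good rational approximation, the group contains two independent elements close to the identity. If the vector field approximating the first has a complete transverse trajectory, then the second acts on a bi-infinite cylinder, and this forces linearizability. If not, a minimum modulus estimate shows that the vector field is nearly linear on a much larger disk than expected.

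Our changes of coordinate are Yoccoz' uniformizing maps, applied to several maps at once as in \cite{Bi} and built by quasiconformal interpolation as in \cite{Sh}. The rigidity of maps on a bi-infinite cylinder is the classical argument for centralizers of parabolic germs; see \cite{ACE}. The examples follow the inverse renormalization of \cite{Y,PM1,PM2}, and our exponential model is adapted from P\'erez-Marco's logarithmic surfaces.

\section{Arithmetic conditions}

Put $\langle q\alpha\rangle=\max_j\operatorname{dist}(q\alpha_j,\Z)$. Let $q_0=1$, and let $q_{n+1}$ be the least $q\ge1$ with $\langle q\alpha\rangle<\epsilon_n:=\langle q_n\alpha\rangle$. Let $p_n\in\Z^N$ be nearest to $q_n\alpha$. We use the standard inequalities (see \cite{La})
\begin{equation}\label{best}
\frac1{2q_{n+1}}\le\epsilon_n\le q_{n+1}^{-1/N},\qquad q_{n+2^N}\ge2q_n .
\end{equation}
The first holds because $q_{n+1}p_n-q_np_{n+1}\ne0$, and the second is Minkowski's theorem. For the third, among $2^N+1$ consecutive vectors $q_m\alpha-p_m$ two lie in the same orthant, and one considers their difference. It follows that $\sum q_n^{-c}<\infty$ for every $c>0$. It also follows that \eqref{P} is equivalent to
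$\sum_k2^{-k}\max_{q\le2^k}\log\log(e/\langle q\alpha\rangle)<\infty$,
a condition preserved when coordinates are added to $\alpha$.

Let $\Gamma=\Z+\Z\alpha_1+\dots+\Z\alpha_N$, with the $\ell^1$ norm $\|\cdot\|$ in this basis. Replacing $\alpha$ by $p_n/q_n$ defines a surjective homomorphism
$$\rho_n:\Gamma\to q_n^{-1}\Z,\qquad|\gamma-\rho_n(\gamma)|\le\epsilon_n\|\gamma\|.$$
Reducing modulo the elements $q_n\alpha_j-p_{n,j}$, we see that $\ker\rho_n$ is generated by elements of norm at most $Cq_n$, and that there is $s_n\in\Gamma$ with $\rho_n(s_n)=1/q_n$ and $\|s_n\|\le Cq_n$. Here $C$ depends only on $N$.

Call $n$ \emph{resonant} if $\log q_{n+1}\ge q_n^{1/2N}$. For large resonant $n$, $\epsilon_n$ is smaller than any fixed power of $1/q_n$. In particular $1/(2q_n)\le s_n\le2/q_n$.

We shall need a family of examples. Let $Q_1$ be a large integer and $Q_{j+1}=m_j!$, where $m_j\ge Q_j^2$. Let $[j]\in\{1,\dots,N\}$ be the residue of $j$ modulo $N$, and let $u_1,\dots,u_N$ be the standard basis of $\Z^N$. Put
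\begin{equation}\label{ex}
x_j=\sum_{i=1}^j\frac{u_{[i]}}{Q_i},\qquad\alpha=\lim x_j .
\end{equation}
An integer relation between $1$ and the coordinates of $\alpha$ would hold for all $x_j$ with $j$ large, so it is trivial.

\begin{lemma}\label{examples}
For $0\le i<j$, the integer vector $V_{ij}=Q_j(x_j-x_i)$ is primitive, has entries in $[0,Q_j]$, and has nonzero $[j]$-th entry. Each $Q_j$ is a resonant denominator of $\alpha$, and $\PP(\alpha)<\infty$ if and only if $\sum Q_j^{-1}\log m_j<\infty$.
\end{lemma}

\begin{proof}
We have $V_{j-1,j}=u_{[j]}$. For $i<j-1$ we have $V_{ij}=u_{[j]}+RV_{i,j-1}$, where $R=Q_j/Q_{j-1}$ is divisible by every integer up to $Q_{j-1}$. So every prime factor of the $[j-1]$-th entry of $V_{ij}$ divides $R$, while the $[j]$-th entry is $1$ modulo $R$. This proves the first assertion.

For $q<Q_j$ we get $\langle q\alpha\rangle\ge1/(2Q_j)$, whereas $\langle Q_j\alpha\rangle\le2Q_j/Q_{j+1}$. Hence $Q_j=q_n$ for some $n$, and $Q_{j+1}/(4Q_j)\le q_{n+1}\le Q_{j+1}$. The $n$-th term of $\PP(\alpha)$ is thus comparable to $Q_j^{-1}\log m_j$. The terms with $Q_j<q_m<Q_{j+1}$ add up to at most $CQ_{j+1}^{-1/2}$.
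\end{proof}

The choice $m_j=Q_j^2$ gives vectors satisfying \eqref{P} for which the terms of \eqref{B} are unbounded.

\section{Renormalization of actions}

In this section $\Gamma$ may be any subgroup of $\R$ with a finite basis of at least two elements of $(0,1]$, and $\|\cdot\|$ is the $\ell^1$ norm in that basis. We fix a small universal constant $\delta>0$. Constants in $O(\cdot)$ are universal and independent of $\delta$, while constants $C$ may depend on $\delta$. We write
$$T_t(z)=z+t,\qquad\Hp_y=\{\Im z>y\},\qquad S(y)=\{|\Re z|<50,\ \Im z>y\}.$$
``Near $i\infty$'' means sufficiently high in any given vertical strip.

An \emph{action of period} $\tau\in\Gamma\cap(0,1]$ is a family of maps $F_\gamma(z)=z+\gamma+e_\gamma(z)$, $\gamma\in\Gamma$, each holomorphic on some upper half-plane, such that near $i\infty$
$$F_\gamma\circ F_{\gamma'}=F_{\gamma+\gamma'},\qquad e_\gamma\to0,\qquad e_\tau=0 .$$
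Every $e_\gamma$ is then $\tau$-periodic. A \emph{conjugacy} is a holomorphic map $\Theta$ defined near $i\infty$ with $\Theta(w)-w\to0$. An action is \emph{linearizable} if it is conjugate to the action by translations. Through $z\mapsto e^{2\pi iz}$, commuting germs correspond to actions of period $1$ of the group of Section 2, and the two notions of linearizability agree.

If $F_a$ and $F_b$ are translations and $a/b\notin\Q$, then each $e_\gamma$ has periods $a$ and $b$, and so vanishes. Hence \emph{an action is linearizable as soon as its restriction to a subgroup of rank at least two is}.

By the Schwarz lemma, a $\tau$-periodic holomorphic function $g$ on $\Hp_y$ which vanishes at $i\infty$ satisfies
\begin{equation}\label{schwarz}
|g(z)|\le e^{-2\pi(\Im z-y)/\tau}\sup|g| .
\end{equation}
We say that $F$ has \emph{height} at most $y$ if, for the basis elements $\gamma$, the functions $e_{\pm\gamma}$ are holomorphic and bounded by $\tau$ on $\Hp_y$. By \eqref{schwarz} and composition we then have, for $W\ge2$,
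\begin{equation}\label{words}
|e_\gamma|\le\delta\tau\quad\text{on }\Hp_{y+C\tau\log W}\quad\text{whenever }\|\gamma\|\le W .
\end{equation}

\subsection{Two estimates}

\begin{lemma}\label{transport}
Let $F$ have period $\tau$ and height at most $y$. Suppose that $\Theta^{-1}F\Theta$ has period $a\le\tau$ and that $|\Theta-\id|\le\tau$ on $S(y)$. Then $\Theta^{-1}F\Theta$ has height at most $y+C\tau$.
\end{lemma}

\begin{proof}
For basis elements $\gamma$, the maps $\Theta^{-1}F_{\pm\gamma}\Theta$ are defined and within $3\tau$ of $T_{\pm\gamma}$ on $\{|\Re w|<2,\ \Im w>y+10\tau\}$. By periodicity the same holds on $\Hp_{y+10\tau}$. Now use \eqref{schwarz} and $a\log(3\tau/a)\le C\tau$.
\end{proof}

\begin{lemma}\label{beltrami}
Let $m:\R\to(0,1/10]$ be nonincreasing and integrable at $+\infty$, with $m(y-t)\le e^{t/\tau}m(y)$ for $t\ge0$. Let $\mu$ be $\tau$-periodic with $|\mu(z)|\le m(\Im z)$. There is a quasiconformal homeomorphism $\chi$ of $\C$ with Beltrami coefficient $\mu$ which commutes with $T_\tau$ and satisfies, for $|z'-z|\le\tau$,
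$$\chi(z')-\chi(z)=z'-z+O(\tau\,m(\Im z)),\qquad\chi(z)-z=O\Big(\int_{\Im z}^\infty m\Big).$$
\end{lemma}

\begin{proof}
Take $\tau=1$. For $0\le t\le1$, let $\chi_t$ have coefficient $t\mu$, commute with $T_1$ and fix $0$. These maps are $2$-quasiconformal. So they send sets of diameter $1$ to sets of diameter $O(1)$, and comparing moduli of annuli gives $|\Im(z'-z)|\le2|\Im(\chi_tz'-\chi_tz)|+O(1)$. On the cylinder, the variational formula of Ahlfors and Bers \cite{AB} reads
$$\partial_t(\chi_tz'-\chi_tz)=\iint_{\C/\Z}\nu_t(\xi)\big[\cot\pi(\chi_tz'-\xi)-\cot\pi(\chi_tz-\xi)\big]\,dA(\xi),$$
where $|\nu_t\circ\chi_t|\le2|\mu|$. Let $|z'-z|\le1$ and $u=|\Im(\xi-\chi_tz)|$. Then $\nu_t(\xi)=O(m(\Im z)e^{2u})$, while the bracket has only simple poles and is $O(e^{-2\pi u})$ for large $u$. The integral is therefore $O(m(\Im z))$, which gives the first estimate. Summing it along vertical lines shows that $\chi_1(z)-z$ has a limit at $i\infty$. Subtracting this limit gives the second estimate.
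\end{proof}

\subsection{Vector fields}\label{vf}

Let $\phi$ be holomorphic and $\tau$-periodic on $\Hp_{y_0-\tau}$, with $\phi(i\infty)=1$ and $|\phi|\le e^M$, where $M\ge2$. Let $\Psi$ be the solution of $\Psi'=\phi\circ\Psi$ with $\Psi(w)-w\to0$ at $i\infty$. It commutes with $T_\tau$. Let $v\ge y_0$ be least such that $\Psi$ extends to a holomorphic map $\Hp_v\to\Hp_{y_0}$.

By the differential equation, $\Psi$ extends across $\partial\Hp_v$, so $\Im\Psi(x_0+iv)=y_0$ for some $x_0$. It is injective on $\overline{\Hp}_v$: if $\Psi(w)=\Psi(w')$, then $\Psi(w+it)=\Psi(w'+it)$ for all $t\ge0$, and $t\to\infty$ gives $w=w'$. The Schwarz and Koebe theorems give $\Im\Psi(w)-y_0\ge\Im w-v$ on $\Hp_v$, and
\begin{equation}\label{koebe}
|\Psi(w)-w|/\tau+|\Psi'(w)-1|=O\big(e^{-2\pi(\Im w-v)/\tau}\big)\qquad(\Im w\ge v+\tau).
\end{equation}

A \emph{ray} is a path which descends vertically from $x+i\infty$ to $x+i(v+2\tau)$ and then proceeds in a fixed direction $s-i$, with $|s|\le1$. We continue $\Psi$ along the ray, and stop at the first point where $\Im\Psi=y_0$. If this point has imaginary part $v-D$, the ray has \emph{depth} $D$. If there is no such point, its depth is infinite.

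\begin{lemma}\label{rays}
\begin{enumerate}
\item[(i)] We always have $v\le y_0+C\tau M$.
\item[(ii)] If all rays have finite depth, then $v\le y_0+C\tau\log M$.
\item[(iii)] If all rays have depth at most $D\tau$, with $D\ge2$, then $v\le y_0+C\tau\log D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\tau=1$ and $y_0=0$. If $|\phi|\le K$ on $\Hp_y$ with $y\ge0$, then \eqref{schwarz} applied to $\phi-1$, followed by integration, gives $v\le y+C\log(2K)$. This proves (i).

Assume that all rays have finite depth. Put $w_0=x_0+\frac12+i(v+2)$ and consider the fan of arcs
$$\Psi(w_0+t(s-i)),\qquad|s|<1/4,\quad0<t<t(s),$$
where $t(s)\ge2$ is the time at which the arc reaches $\R$. We claim that this parametrization is injective modulo $1$.

Flowing backwards and using injectivity on $\overline\Hp_v$, we see that each arc is simple and does not meet $\Psi(\overline\Hp_v)$ for $t>2$. The fan therefore lies between the curve $\Psi(x_0+i[v,\infty))$, which joins $\R$ to $i\infty$, and the translate of this curve by $1$. So it is disjoint from its integer translates.

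Suppose that the arcs with parameters $s_1<s_2$ meet. Their initial parts then form a Jordan curve in $\Hp_0$. The unbounded curve $\Psi(w_0+i(0,\infty))$ avoids it, so near $\Psi(w_0)$ the interior is the narrow sector between the two arcs. Let $s_1<s<s_2$. The field $(s-i)\phi$ makes a constant angle with each arc, so it points strictly inwards along both. Its trajectories can leave the interior only through the two corners. But infinitely many rays of direction $s-i$, with pairwise disjoint images, enter the narrow sector. One of them has infinite depth, a contradiction. This proves the claim.

Consequently, for every $1$-periodic Borel function $g\ge0$,
\begin{equation}\label{area}
\int_{-1/4}^{1/4}\int_1^{t(s)}g(\Psi)\,|\Psi'|^2\,t\,dt\,ds\le\iint_{\Hp_0/\Z}g\,dA .
\end{equation}
By Koebe's theorem $\Im\Psi>v+\frac12$ at $t=1$. So each arc crosses every horizontal band contained in $\{0<\Im z<v+\frac12\}$ during the time $t\ge1$.

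For (iii), let $g$ be the indicator of $\{0<\Im z<v\}$. By Cauchy--Schwarz,
$$v^2\le\Big(2\int_1^{t(s)}g(\Psi)|\Psi'|\,dt\Big)^2\le4\log(D+2)\int_1^{t(s)}g(\Psi)|\Psi'|^2\,t\,dt .$$
Integrating in $s$ and using \eqref{area} gives $v\le8\log(D+2)$.

For (ii), let $g$ be $1/|\phi|$ on a band of width $h$ as above, and $0$ elsewhere. The left side of \eqref{area} is at least $h/4$. Hence $\min|\phi|\le4$ on every horizontal line below height $v+\frac12$. The same holds on higher lines: $\phi$ has no zeros in $\Psi(\Hp_v)\supset\Hp_{v+1/4}$, so $\log|\phi|$ has mean zero on them.

The Milloux--Schmidt inequality (see \cite[\S1]{HKN}) states that a subharmonic function $u\le M$ on the unit disk, with $\inf_{|\zeta|=r}u\le0$ for all $0<r<1$, satisfies $u(\zeta)\le\frac4\pi M|\zeta|^{1/2}$. Applied to $\log|\phi/4|$ in the coordinate $\zeta=e^{2\pi iz}$, it gives $|\phi|\le4e^{4/\pi}$ for $\Im z\ge\pi^{-1}\log M$. The first sentence of the proof now gives (ii).
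\end{proof}

\subsection{Changing the period}

\begin{prop}\label{renorm}
Let $F$ be a nonlinearizable action of period $\tau$ and height at most $y$. Let $a\in\Gamma$ with $0<a\le\delta\tau$, let $W\ge\max(\|a\|,2/\tau)$, and put
$$\mathcal E=\{b\in\Gamma:\ \|b\|\le W,\ |b|\le a\}.$$
There are $y'\ge y$ and a conjugacy $\Theta$, with $|\Theta-\id|\le\tau$ on $S(y')$, such that $\tilde F=\Theta^{-1}F\Theta$ has period $a$ and height at most $y'$. Moreover:
\begin{enumerate}
\item[(a)] $y'\le y+C\tau\log(W/a)$.
\item[(b)] If $\mathcal E\not\subset\Q a$, then $y'\le y+C\tau(\log W+\log\log(1/a))$.
\item[(c)] Given $D\ge1$, either $y'\le y+C\tau\log(WD)$, or $\Theta$ can be chosen so that $\tilde e_b$ is holomorphic and bounded by $a$ on $\Hp_{y'-D}$ for all $b\in\mathcal E$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{words} there is $y_0=y+C\tau\log W$ such that, for all $b\in\mathcal E$, we have $|e_b|\le\delta\tau$ on $\Hp_{y_0-2\tau}$ and $|e_b'|\le\delta$ on $\Hp_{y_0-\tau}$. Apply Section \ref{vf} to
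$$\phi=(F_a-\id)/a,\qquad M=\log(1/a).$$
Let $\ell$ be any ray; by periodicity we may take $|x|\le1$. Put $m(t)=\delta\min(1,e^{(v-t)/\tau})$. Below, $m$ is evaluated at the imaginary part of the point considered.

\emph{Step 1: a uniformizing map along $\ell$.} Since $|a\phi|\le2\delta\tau$, the map $\Psi$ continues to the $1000a$-neighbourhood of $\ell$, with values in $\Hp_{y_0-\tau}$. There $a\Psi''/\Psi'=e_a'\circ\Psi=O(m)$ by \eqref{schwarz}, so $\Psi$ is nearly affine at scale $a$. As $F_a\circ\Psi=\Psi+a\Psi'$, we can write
$$F_a\circ\Psi=\Psi\circ U,\qquad U(w)=w+a+O(am),\quad U'=1+O(m).$$
For $p\in\ell$ and $0\le s\le1$, put $\theta(p+sa)=(1-s)p+sU(p)$. Extend $\theta$ to $|s|\le100$ by $\theta\circ T_a=U\circ\theta$. Then $\theta-\id=O(am)$ and $D\theta=I+O(m)$.

The Beltrami coefficient of $\theta$ is invariant under $T_a$. Extend it periodically, and by zero below the end of $\ell$. Let $\chi$ be given by Lemma \ref{beltrami}, with period $a$. The map $\Theta=\Psi\circ\theta\circ\chi^{-1}$ is holomorphic near the curve $\chi(\ell)$ and satisfies $\Theta\circ T_a=F_a\circ\Theta$.

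Let $t_0$ be the imaginary part of the end of $\chi(\ell)$, with $t_0=-\infty$ if $\ell$ has infinite depth. For $w_0\in\chi(\ell)$ with $\Im w_0>t_0+20a$, we have
\begin{equation}\label{affine}
\Theta'(w)=(1+O(\delta))\,\Theta'(w_0)\qquad(|w-w_0|<10a).
\end{equation}
If $\ell$ has finite depth $D'$, then Lemma \ref{beltrami} gives $t_0\le v-D'+O(\delta(\tau+D'))$.

\emph{Step 2: the new action.} Let $y_1=v+C\tau\log W$. By \eqref{koebe} and Lemma \ref{beltrami}, for $C$ large we have $|\phi-1|\le\tau/1000$ on $\Hp_{y_1-\tau}$, and $|\Theta-\id|\le\tau/10$ on the part of the domain of $\Theta$ above height $y_1$. Extend $\Theta$ horizontally by $\Theta(w+na)=F_a^n(\Theta(w))$. Each iterate adds an error of at most $a\tau/1000$, so $|\Theta-\id|\le\tau$ on $S(y_1)$. The same estimates show that $\Theta(w)-w\to0$ near $i\infty$. Thus $\tilde F$ has period $a$, and by Lemma \ref{transport} its height is at most $y'=y_1+C\tau$. This number does not depend on $\ell$.

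\emph{Step 3: the small elements extend to the end of the ray.} Let $b\in\mathcal E$, and let $t$ be the infimum of the numbers such that $\tilde e_b$ is holomorphic and bounded by $a$ on $\Hp_t$. We claim that $t\le t_0+20a$.

If not, continue the identity $F_b\circ\Theta=\Theta\circ\tilde F_b$ down $\chi(\ell)$ to its first point $w_0$ of height $t$. By \eqref{affine},
$$|F_b(z)-z|\le(2+O(\delta))\,a\,|\Theta'(w_0)|$$
at $z=\Theta(w_0)$. Since $|e_b'|\le\delta$, a bound of the same form holds on the image under $\Theta$ of the disk $|w-w_0|<3a$. So $\Theta^{-1}F_b\Theta$ is defined on this disk and moves points by at most $3a$. By periodicity $\tilde e_b$ extends to $\Hp_{t-2a}$, where it is bounded by $4a$. By \eqref{schwarz} it is bounded by $a$ on $\Hp_{t-a}$, a contradiction.

\emph{Step 4.} Part (a) follows from Lemma \ref{rays}(i). Suppose that $b\in\mathcal E\setminus\Q a$ and that some ray has infinite depth. By Step 3 for this ray, $\tilde e_b$ is entire and bounded, hence zero. Then $\tilde F_a$ and $\tilde F_b$ are translations and $F$ is linearizable, contrary to assumption. So Lemma \ref{rays}(ii) applies, and gives (b). For (c), if some ray has depth at least $3D$, we use that ray and apply Step 3. Otherwise we apply Lemma \ref{rays}(iii).
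\end{proof}

\subsection{Iteration}

To \emph{aim at} $a$ means to apply Proposition \ref{renorm} if $a\le\delta\tau$, and to do nothing otherwise. In both cases the period afterwards is at most $a/\delta$. The \emph{cost} of a change of period is $y'-y$.

\begin{lemma}\label{cost}
Let $F^{m+1}=\Theta_m^{-1}F^m\Theta_m$, $m\ge0$, be actions of the group of Section 2, with periods $\tau_0=1$ and $\tau_{m+1}\le\delta\tau_m$. Suppose that, for some $y$, all $F^m$ have height at most $y$ and $|\Theta_m-\id|\le\tau_m$ on $S(y)$. Then $F^0$ is linearizable.
\end{lemma}

\begin{proof}
Since $\sum\tau_m\le2$, the maps $\Theta_0\circ\dots\circ\Theta_m$ are defined and within $2$ of the identity on $\{|\Re w|<10,\ \Im w>y+3\}$. For basis elements $\gamma$ we have $|F^m_\gamma-T_\gamma|\le\tau_m\to0$. So any limit $\Theta$ of these compositions satisfies $F^0_\gamma\circ\Theta=\Theta\circ T_\gamma$. Taking $\gamma=1$ shows that $\Theta-\id$ is periodic. It is also bounded, so it has a limit at $i\infty$, which we remove by precomposing with a translation.
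\end{proof}

\section{Linearization}

In both proofs we assume that the action of period $1$ defined by the germs is not linearizable. We then make infinitely many changes of period at finite total cost, which contradicts Lemma \ref{cost}.

\begin{proof}[Proof of Theorem \ref{T1}]
Among the numbers $|q_n\alpha_j-p_{n,j}|\in\Gamma$, let $a_n=\epsilon_n$ be the largest and $b_n$ another one. They are rationally independent and have norm at most $2q_n$. We treat the large indices $n$ in turn, ending each time by aiming at $a_n$. By \eqref{best}, the period when we come to $n$ lies between $1/(2q_n)$ and $Cq_n^{-1/N}$. (The first index is an exception, but its cost is finite.)

If $n$ is not resonant, we aim at $a_n$. By Proposition \ref{renorm}(a) the cost is at most $Cq_n^{-1/N}\log q_{n+1}\le Cq_n^{-1/2N}$.

If $n$ is resonant, we first aim at $s_n$, at cost at most $Cq_n^{-1/N}\log q_n$. The period is now at most $C/q_n$. We then aim at $a_n$, with $W=Cq_n$. Since $b_n\in\mathcal E$, part (b) bounds the cost by
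$$C\,\frac{\log q_n+\log\log q_{n+1}}{q_n}.$$
The total cost is finite. The periods tend to zero, so infinitely many changes are made.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\alpha$ as in \eqref{ex}, with $m_j=2^{\lceil Q_j/j\rceil}$. By Lemma \ref{examples}, $\PP(\alpha)=\infty$. Also $\log\log Q_{j+1}\le CQ_j/j$. Say that we are at \emph{stage} $i$ if the period lies in $[1/(2Q_i),Q_i^{-1/2}]$. Some large stage can be reached at finite cost.

From stage $i$, first aim at $s_n$, where $q_n=Q_i$. This costs at most $CQ_i^{-1/2}\log Q_i$. The coordinates $b_1,\dots,b_N$ of $b=Q_i(\alpha-x_i)$ are positive elements of $\Gamma$ of norm at most $2Q_i$. The largest, $a$, is comparable to $Q_i/Q_{i+1}$. Apply Proposition \ref{renorm} to $a$, with $W=CQ_i$ and $D=Q_i^2$. This brings us to stage $i+1$. In the first alternative of (c) the cost is at most $CQ_i^{-1}\log Q_i$, and we go on from there.

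In the second alternative the cost is at most $C/i$, by (b). We show that stage $2i+1$ can then be reached almost for free. Let $y'$ be the new height, and let $\Lambda$ be the group with basis $b_1,\dots,b_N$. The restriction of the action to $\Lambda$ is nonlinearizable and has height at most $y'-Q_i^2$. We renormalize this restriction. For $k\in\Z^N$ and $j>i$,
$$k\cdot b=\frac{Q_i}{Q_j}\,k\cdot V+Q_i\,k\cdot(\alpha-x_j),\qquad V=V_{ij}.$$
Since $V$ is primitive, we can choose $k$ of norm at most $CQ_j$ with $k\cdot V=1$. This gives $\sigma_j\in\Lambda$ with $Q_i/(2Q_j)\le\sigma_j\le2Q_i/Q_j$.

Next take $k=V^{[j]}u_l-V^lu_{[j]}$ for $l=[j+1]$ and for $l=[j+2]$, where superscripts denote entries. The residues $[j],[j+1],[j+2]$ are distinct because $N\ge3$. Both vectors are orthogonal to $V$, and they give rationally independent elements $a_j,a_j'\in\Lambda$ of norm at most $2Q_j$ with
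$$\frac1{2Q_{j+1}}\le a_j\le Q_{j+1}^{-1/2},\qquad|a_j'|\le\frac{CQ_j^2}{Q_{j+2}}\le a_j .$$

For $j=i+1,\dots,2i$, aim at $\sigma_j$ and then at $a_j$. By parts (a) and (b) of Proposition \ref{renorm}, the height of the action of $\Lambda$ rises in all by at most
$$C\sum_{j=i+1}^{2i}\Big(Q_j^{-1/2}\log Q_j+\frac{Q_i}j\Big)\le CQ_i<Q_i^2 .$$
So each conjugacy used is within the current period of the identity on $S(y')$. We apply these conjugacies to all of $\Gamma$. By Lemma \ref{transport}, the height of the full action rises by at most $C$ times the sum of the periods, which is at most $Ca$. We are now at stage $2i+1$.

The indices $i$ at which the second alternative occurs at least double each time. So the costs $C/i$ have a finite sum, and so do all the other costs.
\end{proof}

\section{Nonlinearizable germs}

Now $\Gamma$ is the group of Section 2, all actions are actions of $\Gamma$, and constants may depend on $N$. Given an action, a subgroup $\Lambda$ is \emph{$R$-close on} $\Hp_y$ if $e_\gamma$ is holomorphic and bounded by $1/R$ on $\Hp_y$ for all $\gamma\in\Lambda$ with $\|\gamma\|\le R$. We write $\exp_k$ for the $k$-th iterate of $\exp$.

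\subsection{The model}

Let $q$ be a large real number, and put $E=\exp_3q$ and $q^*=\exp_4q$. We fix the following data:
\begin{itemize}
\item subgroups $\Lambda\subset\Gamma'\subset\Gamma$ generated by elements of norm at most $q$, with $\Lambda$ of rank two;
\item a number $B\in[q^2,e^q]$ and a surjective homomorphism $\rho:\Gamma'\to q^{-1}\Z$ with $|\gamma-\rho(\gamma)|\le e^{-B^4}\|\gamma\|$;
\item an element $\tau\in\Lambda\cap(0,1]$ with $\|\tau\|\le q$ and $\rho(\tau)\ne0$.
\end{itemize}
Put $k(\gamma)=q\rho(\gamma)$, $d=k(\tau)\ge1$ and $\omega=\tau/d$, so that $\omega$ is extremely close to $1/q$. Call an element \emph{short} if its norm is at most $q^C$. Short elements of $\ker\rho$ have absolute value at most $e^{-B^2}$. The positive generator $\nu$ of $\Lambda\cap\ker\rho$ is short.

For $\gamma\in\Gamma'$ with $\|\gamma\|\le q$, the number $t_\gamma=\gamma-k(\gamma)\omega$ satisfies
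\begin{equation}\label{times}
|t_\gamma|\le q^Ce^{-B^4},\qquad\text{and}\qquad|t_\gamma|\le q^C\nu\ \text{ if }\gamma\in\Lambda .
\end{equation}
The second bound holds because $d\,t_\gamma$ is then a short element of $\Z\nu$.

We use two entire vector fields. With $\xi=Be^{2\pi iz/\omega}$ and $M=\lceil B^2\rceil$, they are
$$\text{(I)}\quad X(z)=(1+\xi/M)^M,\qquad\qquad\text{(II)}\quad X(z)=e^\xi .$$
Let $\Fl(z,t)$ be the complex flow of $X$. Let $G$ be the primitive of $1/X$ with $G(z)-z\to0$ at $i\infty$. It commutes with $T_\omega$. In both cases $|X|^{\pm1}\le e^{CB}$ and $|G-\id|\le e^{CB}$ on $\Hp_{-5\omega}$. On $\Hp_{-q-2}$ we have
\begin{equation}\label{deep}
|X|\le e^{CB^3}\le E\ \text{ in case (I)},\qquad|X|\le E,\ \ |G-\id|\le E\ \text{ in case (II)}.
\end{equation}

On the strips $R_j=\{|\Re z-j\omega|<\omega/8\}$ we have $|X|\ge1+|\xi|/2$, so $G$ extends to them. Integrating vertically, $G(z)=z+O(\omega|\xi|)$ where $|\xi|\le1$, and $G$ varies by $O(\omega)$ on the part of $R_j$ where $|\xi|\ge1$. Hence, for a suitable constant $C_0$,
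\begin{equation}\label{gain}
\Im G(z)\ge\max(h+\omega,\ \Im z-1)\ \text{ on }R_j,\qquad h:=\frac{\log B-C_0}{2\pi q}.
\end{equation}
Define $v_l$ by $iv_l=G(-il\omega)$. Then $v_1>v_2>v_3>v_4>h$, with gaps at least $e^{-CB}$.

The inverse $G^{-1}$ extends to an injective map $\Hp_{v_4}\to\Hp_{-4\omega}$. To see this, regard $\xi\circ G^{-1}$ as a power series in $\zeta=e^{2\pi iw/\omega}$. It solves $\zeta\,d\xi/d\zeta=\xi X$, and $X$ is a series in $\xi$ with nonnegative coefficients. So the solution has nonnegative coefficients too. It continues along the positive axis up to the point corresponding to $w=iv_4$, and the assertion follows from Pringsheim's theorem. The map $G^{-1}$ preserves the lines $\Re w=j\omega$, and hence the strips between them.

\subsection{Inverse renormalization}

\begin{prop}\label{insert}
Let $F$ be an action of period $\tau^*$ for which $\Gamma'$ is $q^*$-close on $\Hp_h$ and $\ker\rho$ is $q^*$-close on $\Hp_{-q^*}$. Assume that
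$$\text{\rm(I)}\quad\tau^*=\nu,\qquad\text{or}\qquad\text{\rm(II)}\quad\nu\le E^{-2},$$
and use the corresponding model. There is a conjugacy $P$ such that $\tilde F=PFP^{-1}$ has period $\tau$, and for $\tilde F$ the group $\Gamma'$ is $q$-close on $\Hp_0$ and $\Lambda$ is $q$-close on $\Hp_{-q}$. Moreover
\begin{equation}\label{Pest}
|P(w)-G^{-1}(w)|\le E^{-1}e^{-\Im w}\qquad(|\Re w|<q,\ \Im w>v_2).
\end{equation}
The same bound holds with $E^{-2}$ in place of $E^{-1}$ for $|\Re w|<2q$, $\Im w>v_3$.
\end{prop}

\begin{proof}
Call an error \emph{negligible} if it is at most $E^Ce^{-\Im z}/q^*$.

\emph{Charts.} Write $k(\Lambda)=d_0\Z$. Choose short elements $\sigma\in\Gamma'$ and $\lambda\in\Lambda$ with $k(\sigma)=1$ and $k(\lambda)=d_0$. For $j=j_0+j_1d_0+j_2d$, with $0\le j_0<d_0$ and $0\le j_1<d/d_0$, put
$$\sigma_j=j_0\sigma+j_1\lambda+j_2\tau,\qquad w_j=G-\sigma_j .$$
Then $k(\sigma_j)=j$ and $\sigma_{j+d}=\sigma_j+\tau$. For $\gamma\in\Gamma'$ with $\|\gamma\|\le q$, the element
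$$\beta=\beta(\gamma,j)=\gamma+\sigma_j-\sigma_{j+k(\gamma)}$$
is short and lies in $\ker\rho$. It lies in $\Z\nu$ if $\gamma\in\Lambda$, and it is zero if $\gamma=\tau$.

\emph{Gluing.} On $R_j\cap\Hp_{-q-3/2}$ put
$$g_j(z)=\Fl\big(z,\,e_{\sigma_j-\sigma_{j-1}}(w_j(z))\big).$$
By \eqref{schwarz}, \eqref{deep} and \eqref{gain}, this is well defined and $g_j-\id$ is negligible. Near $i\infty$ we have $w_{j-1}\circ g_j=F_{\sigma_j-\sigma_{j-1}}\circ w_j$. Also $g_{j+d}\circ T_\tau=T_\tau\circ g_j$. Let
$$S_j=\{(j-\tfrac1{10})\omega<\Re z<(j+\tfrac{11}{10})\omega,\ \Im z>-q-1\}.$$
We construct holomorphic maps $\Phi_j$ on $S_j$ with $\Phi_j-\id$ negligible and
\begin{equation}\label{glue}
\Phi_{j-1}\circ g_j=\Phi_j,\qquad\Phi_{j+d}\circ T_\tau=T_\tau\circ\Phi_j .
\end{equation}
Let $\vartheta$ be a fixed smooth function equal to $1$ on $(-\infty,-\frac1{40}]$ and to $0$ on $[\frac1{40},\infty)$. Define $\theta_j$ to be $z+\vartheta(\Re z/\omega-j)(g_j(z)-z)$ near $\Re z=j\omega$, to be $\theta_{j+1}\circ g_{j+1}^{-1}$ near $\Re z=(j+1)\omega$, and to be the identity in between. The smooth maps $\theta_j$ satisfy \eqref{glue}. The Beltrami coefficients of the $\theta_j^{-1}$ therefore agree on overlaps, and form a negligible $\tau$-periodic coefficient. Extend it by zero below, take $\chi$ from Lemma \ref{beltrami}, and put $\Phi_j=\chi\circ\theta_j$.

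\emph{The conjugacy.} Near the strip $j\omega\le\Re w\le(j+1)\omega$, put
$$P(w)=\Phi_j\circ w_j^{-1}\circ F_{-\sigma_j}(w)=\Phi_j\circ G^{-1}\big(w+e_{-\sigma_j}(w)\big).$$
By \eqref{glue}, consecutive formulas agree near $i\infty$, and hence on the whole overlap. For $|\Re w|<2q$ the elements $\sigma_j$ are short. So $P$ is defined there down to height $v_3$, and $P-G^{-1}$ is negligible. This gives \eqref{Pest} and its stronger form.

\emph{The new action.} Let $\gamma\in\Gamma'$, $\|\gamma\|\le q$, and $k=k(\gamma)$. Near $i\infty$ we have $\tilde F_\gamma\circ\Phi_j=\Phi_{j+k}\circ A$, where
$$A(z)=w_{j+k}^{-1}\circ F_\beta\circ w_j(z)=\Fl\big(z,\,t_\gamma+e_\beta(w_j(z))\big)+k\omega .$$
For $\gamma=\tau$ this gives $\tilde F_\tau=T_\tau$. In general, wherever the last expression is defined and the flow displacement is much smaller than $\omega$, the formula $\Phi_{j+k}\circ A\circ\Phi_j^{-1}$ continues $\tilde F_\gamma$. The continuations for consecutive $j$ agree, because they agree near $i\infty$.

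On $\Hp_{-\omega}$ we have $w_j(z)\in\Hp_{-q^*}$, so by \eqref{times} the displacement is at most $e^{CB}(q^Ce^{-B^4}+1/q^*)$. Hence $\Gamma'$ is $q$-close on $\Hp_0$.

Finally let $\gamma\in\Lambda$ and $z\in\Hp_{-q-1}$. In case (I) we have $e_\beta=0$, since $\beta\in\Z\nu$. So the zeros of $X$ cause no difficulty, and the displacement is at most $e^{CB^3}q^Ce^{-B^4}$. In case (II) we have $w_j(z)\in\Hp_{-q^*}$ by \eqref{deep}, and the displacement is at most $E(q^CE^{-2}+1/q^*)$. In both cases $\Lambda$ is $q$-close on $\Hp_{-q}$.
\end{proof}

The \emph{linearizer} of an action $F$ is the conjugacy $\psi$ with $F_\gamma\circ\psi=\psi\circ T_\gamma$ for all $\gamma$.

\begin{lemma}\label{lift}
Let $F$ and $\tilde F=PFP^{-1}$ have periods $\tau^*\le e^{-B^2}$ and $\tau$, where $P$ satisfies \eqref{Pest}. Suppose that $\Gamma$ is $1$-close on $\Hp_0$ for $\tilde F$, and that $\tilde F$ has a linearizer $\tilde\psi:\Hp_y\to\Hp_0$. Then the linearizer $\psi$ of $F$ extends to a map $\Hp_{y+\tau}\to\Hp_h$.
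\end{lemma}

\begin{proof}
If $\tilde\psi(u)=\tilde\psi(u')$, then $\tilde\psi(u+t)=\tilde\psi(u'+t)$ for $t\in\Gamma$, and hence for $\Im t\ge0$. So $\tilde\psi$ is injective, and by Koebe's theorem $|\tilde\psi-\id|\le C$ on $\Hp_{y+\tau}$.

Near $i\infty$ we have $\psi=P^{-1}\circ\tilde\psi$, and $\psi$ commutes with $T_{\tau^*}$. Let $y_1$ be least such that $\psi$ extends to a map $\Hp_{y_1}\to\Hp_{v_1}$, and suppose that $y_1>y+\tau$. By \eqref{Pest}, $P$ changes real parts by at most $1$. Continuing downwards, we obtain
$$P\circ\psi=\tilde\psi,\qquad|\Re\psi(u)-\Re u|\le C\qquad(|\Re u|\le q/2,\ \Im u>y_1).$$
By \eqref{Pest} and Cauchy's estimate, $P'\ne0$ for $|\Re w|\le q-1$, $\Im w\ge v_1$. If $\inf\Im\psi>v_1$, local inverses of $P$ would therefore continue $\psi$ across $\partial\Hp_{y_1}$, contradicting minimality. So $\inf\Im\psi=v_1$.

By periodicity there is $u$ with $|\Re u|\le C$ and $|\psi(u)-iv_1|\le2\tau^*$. Then $\tilde\psi(u)=P(\psi(u))$ is within $2\tau^*e^{CB}+1/E<\omega$ of $G^{-1}(iv_1)=-i\omega$. This is impossible, since $\tilde\psi$ takes values in $\Hp_0$.
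\end{proof}

\subsection{Iteration}\label{iter}

A \emph{type} for a subgroup $\Gamma'$ is a triple $\mathcal T=(\Lambda,\tau,R)$, where $\Lambda\subset\Gamma'$ has rank two, $\tau\in\Lambda\cap(0,1]$ and $R\ge1$. An action \emph{has type $\mathcal T$ at height $y$} if its period is $\tau$, the group $\Gamma'$ is $R$-close on $\Hp_y$, and $\Lambda$ is $R$-close on $\Hp_{y-R}$.

Suppose that we have types $\mathcal T_i=(\Lambda_i,\tau_i,R_i)$ for $\Gamma$, $i\ge0$, with $\tau_0=1$ and $\sum\tau_i<\infty$. Suppose also that for each $i\ge1$ we have a model, with parameters $h$ and $B$ and with $\tau=\tau_{i-1}$, and a number $0<h_i\le h$, such that $\tau_i\le e^{-B^2}$ and
\begin{itemize}
\item[($*$)] every action of type $\mathcal T_i$ at height $h_i$ is conjugate, by a map satisfying \eqref{Pest}, to an action of type $\mathcal T_{i-1}$ at height $0$.
\end{itemize}

\begin{lemma}\label{limit}
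If $\sum h_i=\infty$, there is a nonlinearizable action of period $1$.
\end{lemma}

\begin{proof}
Put $y_i=h_1+\dots+h_i$. For each $s$, start with the action by translations, which has type $\mathcal T_s$. Apply ($*$), translated upwards by $y_{i-1}$, for $i=s,s-1,\dots,1$. Let $s\to\infty$. By Montel's theorem and a diagonal argument, we obtain actions $F^i$ of type $\mathcal T_i$ at height $y_i$, for all $i\ge0$, and conjugacies between consecutive ones satisfying the translated estimate \eqref{Pest}.

If $F^0$ were linearizable, its linearizer would map some $\Hp_y$ into $\Hp_0$. By Lemma \ref{lift}, the linearizer of $F^i$ would map $\Hp_{y+\tau_0+\dots+\tau_{i-1}}$ into $\Hp_{y_i}$. The Schwarz lemma would then give $y_i\le y+\sum\tau_j$ for all $i$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The terms of $\PP(\alpha)$ with $\log\log q_{n+1}<\sqrt{q_n}$ have a finite sum. So the sum of $\min(1,q_n^{-1}\log\log q_{n+1})$ over the remaining indices diverges. Two successive large such indices $n<n'$ satisfy $q_{n'}\ge\exp q_n$. Keeping one index in five, we find large $n_1<n_2<\cdots$ for which the sum still diverges and $q_{n_{i+1}}\ge\exp_5q_{n_i}$.

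At step $i$ we take
$$\Gamma'=\Gamma,\quad q=q_{n_i},\quad\rho=\rho_{n_i},\quad B=\min\big(e^q,(\log1/\epsilon_{n_i})^{1/4}\big),\quad h_i=h .$$
By \eqref{best} we have $B\ge q^2$ and $\sum h_i=\infty$.

Put $\Lambda_0=\Z+\Z\alpha_1$ and $\tau_0=1$. For $i\ge1$ put $\Lambda_i=\ker\rho_{n_i}$, which has rank two because $N=2$. Let $R_i=q_{n_{i+1}}$ for all $i\ge0$. Step $i$ uses $\Lambda=\Lambda_{i-1}$ and $\tau=\tau_{i-1}$, so its element $\nu$ generates $\Lambda_{i-1}\cap\Lambda_i$. It remains to choose $\tau_i\in\Lambda_i$ with $\rho_{n_{i+1}}(\tau_i)\ne0$.

If $\rho_{n_{i+1}}(\nu)\ne0$, take $\tau_i=\nu$. Then step $i$ is in case (I). Otherwise $\nu\le\epsilon_{n_{i+1}}\|\nu\|\le E^{-2}$, so step $i$ is in case (II). We then take for $\tau_i$ any short positive element of $\Lambda_i$ outside $\Lambda_{i+1}$; one exists because these two kernels differ.

In both cases $\tau_i\le e^{-B^2}$. Since $R_i\ge q^*+1$, Proposition \ref{insert} gives ($*$), and Lemma \ref{limit} applies.
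\end{proof}

For larger $N$, the group $\ker\rho$ has rank greater than two. We extend its domain by a separate induction.

\begin{proof}[Proof of Theorem \ref{T4}]
Choose $0<c<1$ such that $\log\log q_{n+1}\ge5cq_n$ for infinitely many $n$, and consider only these $n$. Say that a conjugacy $P$ is \emph{$\kappa$-small above $y$} if $|P(w)-w|\le\kappa e^{y-\Im w}$ for $|\Re w|<1/\kappa$ and $\Im w>y$. We prove the following by induction on $r\ge2$.

\smallskip
$(A_r)$ \emph{Let $\Gamma'\subset\Gamma$ have rank $r$, let $\tau\in\Gamma'\cap(0,1]$, and let $0<\kappa<1$. There is a type for $\Gamma'$, of period at most $\tau$, such that every action of that type at height $0$ is conjugate, by a map $\kappa$-small above $\kappa$, to an action of period $\tau$ for which $\Gamma'$ is $\kappa^{-1}$-close on $\Hp_{-1/\kappa}$.}
\smallskip

For $r=2$, take the type $(\Gamma',\tau,1/\kappa)$ and the identity conjugacy.

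Let $\Gamma'$ have rank $r\ge3$, assume $(A_{r-1})$, and let $\mathcal T=(\Lambda,\tau,R)$ be a type for $\Gamma'$. Write $\rho_n(\Gamma')=q^{-1}\Z$. Then $q\le q_n$, and $q\to\infty$ with $n$ because $\Gamma'$ is dense in $\R$. For large $n$, the restriction $\rho$ of $\rho_n$ to $\Gamma'$ and the number $B=e^{cq}$ are admissible data. Also $q\ge R$ and $h':=h-1/q\ge c/7$.

Apply $(A_{r-1})$ to $\ker\rho$ and $\nu$, translated to height $h'$, with a parameter $\kappa'$ extremely small in terms of $q$. This gives a type $\mathcal T^*=(\Lambda^*,\tau^*,R^*)$ with $\tau^*\le\nu$. We enlarge $R^*$ to exceed $1/\kappa'$, and regard $\mathcal T^*$ as a type for $\Gamma'$.

An action of type $\mathcal T^*$ at height $h'$ is then conjugate, by a map $P_1$ which is $\kappa'$-small above $h'+\kappa'$, to an action of period $\nu$ for which $\ker\rho$ is $q^*$-close on $\Hp_{-q^*}$. Since $P_1$ is so close to the identity, $\Gamma'$ is $q^*$-close on $\Hp_h$ for the new action. Case (I) of Proposition \ref{insert} now gives an action of type $\mathcal T$ at height $0$.

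The composite $P\circ P_1$ satisfies \eqref{Pest}, by the stronger form of that estimate. Moreover $G^{-1}(w)-w=O(\omega e^{2\pi(h-\Im w)/\omega})$ for $\Im w\ge h+C\omega$. So for any prescribed $\kappa''>0$, the composite is $\kappa''$-small above $h'+\kappa''$ once $n$ is large.

This passage from $\mathcal T$ to $\mathcal T^*$ gains at least $c/7$ in height. To prove $(A_r)$, start from a type $(\Lambda,\tau,1/\kappa)$ with $\Lambda$ any rank two subgroup of $\Gamma'$ containing $\tau$. Repeat the passage $\lceil7/(c\kappa)\rceil$ times with $\kappa''$ small, and translate so that the last height is $0$.

Finally, take $\Gamma'=\Gamma$ and repeat the passage indefinitely, starting from $(\Z+\Z\alpha_1,1,1)$, with $n$ growing fast enough that the periods are summable. This gives ($*$) with $h_i\ge c/7$, and Lemma \ref{limit} applies.
\end{proof}

\section{Appendix}

We compare \eqref{P} with the conditions of \cite{Bi}. The algorithm used there produces a sequence of bases of $\Gamma$ by positive elements, with largest elements $1=\tau_0>\tau_1>\cdots$. At each step one chooses another basis element as $\tau_{n+1}$, and replaces each of the others by its distance to $\tau_{n+1}\Z$. Up to a bounded error, $\mathcal B'(\alpha)$ is the infimum over all choices of
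$$\sum_n\tau_n\log\log(e\tau_n/\tau_{n+1}).$$
The function $\mathcal B(\alpha)$ is defined with a single logarithm, so its finiteness implies that of $\mathcal B'(\alpha)$.

\begin{prop}
If $\mathcal B'(\alpha)<\infty$, then $\PP(\alpha)<\infty$.
\end{prop}

\begin{proof}
Each step multiplies the largest norm of a basis element by at most $3\tau_n/\tau_{n+1}$, and $\tau_n\le2^{1-n}$. Hence $\|\tau_{n+1}\|\le3^n/\tau_n\le4\tau_n^{-3}$.

The nonresonant terms of $\PP(\alpha)$ have a finite sum. For a large resonant index $m$, choose $n$ with $\tau_{n+1}<1/(2q_m)\le\tau_n$. Then $\|\tau_{n+1}\|\le32q_m^3$, so $\rho_m(\tau_{n+1})=0$. It follows that $\tau_{n+1}\le32q_m^3\epsilon_m\le q_{m+1}^{-1/2N}$, and therefore
$$\log\log q_{m+1}\le C+\log\log(e/\tau_n)+\log\log(e\tau_n/\tau_{n+1}).$$
By \eqref{best}, the indices $m$ attached to a given $n$ satisfy $\sum1/q_m\le C\tau_n$. Summing over $n$ proves the proposition.
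\end{proof}

Finally, \eqref{P} gives no lower bound on the Siegel disk of germs univalent on the unit disk. Let $X(z)=1-c\,\epsilon_n^{-1}e^{2\pi iq_nz}$, with $c$ a small constant. Compose $T_{p_{n,j}/q_n}$ with the flow of $X$ at time $\alpha_j-p_{n,j}/q_n$. For large $n$ these maps are univalent on $\Hp_0$. They define commuting germs with rotation vector $\alpha$, and the zeros of $X$ give a periodic orbit of modulus $(\epsilon_n/c)^{1/q_n}$. For the vectors \eqref{ex} with $m_j=Q_j^2$, this modulus is arbitrarily small, although $\PP(\alpha)<\infty$.

\begin{thebibliography}{HKN}

\bibitem[AB]{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem[ACE]{ACE} A. Avila, D. Cheraghi and A. Eliad, \emph{Analytic maps of parabolic and elliptic type with trivial centralisers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 39 (2022), 885--903.

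\bibitem[Bi]{Bi} K. Biswas, \emph{Simultaneous linearization of germs of commuting holomorphic diffeomorphisms}, arXiv:0911.2766.

\bibitem[Br]{Br} A. D. Brjuno, \emph{Analytic form of differential equations}, Trans. Moscow Math. Soc. 25 (1971), 131--288.

\bibitem[FK]{FK} B. Fayad and K. Khanin, \emph{Smooth linearization of commuting circle diffeomorphisms}, Ann. of Math. 170 (2009), 961--980.

\bibitem[HKN]{HKN} U. Hellsten, B. Kjellberg and F. Norstad, \emph{Subharmonic functions in a circle}, Ark. Mat. 8 (1970), 185--193.

\bibitem[La]{La} J. C. Lagarias, \emph{Best simultaneous Diophantine approximations I}, Trans. Amer. Math. Soc. 272 (1982), 545--554.

\bibitem[Mo]{Mo} J. Moser, \emph{On commuting circle mappings and simultaneous Diophantine approximations}, Math. Z. 205 (1990), 105--121.

\bibitem[PM1]{PM1} R. P\'erez-Marco, \emph{Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I.~Arnold}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 565--644.

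\bibitem[PM2]{PM2} R. P\'erez-Marco, \emph{Non linearizable holomorphic dynamics having an uncountable number of symmetries}, Invent. Math. 119 (1995), 67--127.

\bibitem[Ra]{Ra} J. Raissy, \emph{Holomorphic linearization of commuting germs of holomorphic maps}, arXiv:1005.3434.

\bibitem[Sh]{Sh} M. Shishikura, \emph{Bifurcation of parabolic fixed points}, in: The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000, 325--363.

\bibitem[Si]{Si} C. L. Siegel, \emph{Iteration of analytic functions}, Ann. of Math. 43 (1942), 607--612.

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\end{thebibliography}

\end{document}
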